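# The Hall algebra of a surface: a Jordan decomposition and Haiden's injectivity conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the derived Hall algebra of the Fukaya category of every graded marked surface with boundary, and in particular of the perfect derived category of every gentle algebra. Twisted by the Euler form, it is a tensor product of explicitly presented algebras, indexed by the cuspidal representations of the groups $GL_r(\mathbb F_q)$ up to duality. The factors are Legendrian skein algebras with parameter $q^r$. We also prove Haiden's conjecture that the Legendrian skein algebra of any such surface embeds in its Hall algebra.

## 1. Introduction

### 1.1. Previous results

Derived Hall algebras were introduced by Toën [T], who computed them for hereditary categories. For gentle algebras, explicit descriptions have been limited to quivers with at most one cycle.

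- Keller, Yang and Zhou [KYZ] treated graded dual numbers.
- Bobiński and Schmude [BS] treated one-cycle gentle algebras of infinite global dimension.
- Chen and Yang [CY] treated graded one-cycle gentle algebras whose winding invariant is not $0$ or $\pm1$.

Derived categories of gentle algebras are Fukaya categories of surfaces [HKK, LP], and one cycle corresponds to the annulus. Cooper and Samuelson proposed that Hall algebras of surfaces should be skein algebras. They presented the composition subalgebras for disks and for annuli with enough marked intervals [CS1, CS2].

Haiden [H1] constructed, for every graded marked surface, a homomorphism $\Phi$ from its Legendrian skein algebra to its Hall algebra. He proved that $\Phi$ is bijective for disks and injective for the unmarked annulus with the standard grading. He conjectured that it is always injective. In general it is not surjective.

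We prove this conjecture and determine the rest of the Hall algebra, for any genus and any number of boundary components.

### 1.2. The categories

Let $k=\mathbb F_q$ and $v=\sqrt q>0$. For a finite-dimensional graded $k$-space $W$, let $\chi(W)$ be its Euler characteristic, and put
$$\{W\}=\prod_{i\ge0}|W^{-i}|^{(-1)^i}.$$
If $W$ is an acyclic complex, then $\{W\}=|Z^1W|$.

A *graded ribbon graph* $\Gamma$ is a finite set of half-edges, partitioned into totally ordered sets called *vertices*. Some half-edges are grouped into disjoint pairs $e=(a,b)$, called *edges*, each carrying an integer $m_e$. The other half-edges are *legs*. We compare half-edges only when they belong to the same vertex.

An object of the dg category $\mathcal C(\Gamma)$ is a pair $(V,d)$. Here $V=(V_h)$ assigns a finite-dimensional graded space to each half-edge, and for each edge $V_b$ is $V_a$ with degrees raised by $m_e$. Put
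$$\operatorname{Hom}(V',V)=\big\{(x_{ij}:V'_j\to V_i)_{i\le j}\ \big|\ x_{aa}=x_{bb}\text{ for all edges }(a,b)\big\}.$$
We require $d\in\operatorname{Hom}^1(V,V)$ to be an acyclic differential on $\bigoplus V_h$, and we write $d_h=d_{hh}$. The category $\mathcal C(\Gamma)$ is pretriangulated.

Its twisted Hall algebra $\mathcal H(\Gamma)$ has a $\mathbb C$-basis of isomorphism classes in $H^0\mathcal C(\Gamma)$, with product
$$[M]*[M']=\frac{v^{\chi(\operatorname{Hom}(M',M))}}{\{\operatorname{Hom}(M',M)\}}\sum_{\delta\in Z^1\operatorname{Hom}(M',M)}[M\oplus_\delta M'].\tag{1}$$
Here $M\oplus_\delta M'$ is the extension defined by $\delta$. Without the power of $v$, this is Toën's algebra in the normalization of [H1].

**Surfaces.** Take a rectangle with vertical line field for each vertex, and place its half-edges along the right side from bottom to top. Attach a band for each edge, respecting orientations, and mark a boundary point for each leg. Extend the line field so that the Maslov potential of a strand at $b$ exceeds that at $a$ by $m_e$.

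Every compact oriented graded surface $S$ without closed components, with a finite set $N\subset\partial S$, arises in this way. The category $\mathcal C(\Gamma)$ is the standard ribbon-graph model of its Fukaya category $\mathcal F^\vee(S,N)$: the homotopy limit of categories of acyclic filtered complexes, glued along their graded pieces ([DK, HKK], [H1, §1.1]).

**Gentle algebras.** Let $\Lambda=kQ/I$ be a finite-dimensional gentle algebra. Take its maximal nonzero paths, and add trivial paths so that each vertex of $Q$ is visited exactly twice. Then $\Lambda$ is a subalgebra of a product of triangular matrix algebras, one for each path. It is cut out by equating the two diagonal entries belonging to each vertex of $Q$. So bounded complexes of projectives are pairs $(V,d)$ as above, with all $m_e=0$, but without acyclicity.

Add a last leg at every vertex, and call the resulting graph $\Gamma_\Lambda$. Forgetting these legs is essentially surjective, by taking cones of identities. On Hom complexes it is surjective with acyclic kernel. Hence
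$$H^0\mathcal C(\Gamma_\Lambda)\simeq K^b(\operatorname{proj}\Lambda).$$

### 1.3. The ruling algebra

Let $u$ be an indeterminate and $z=u-u^{-1}$. A *word* is a finite sequence of letters at each vertex, and a letter is an integer, called its degree. A *ruling* $\rho$ of a word is a partition of its letters into pairs, called *chords*. The two letters of a chord must lie at the same vertex, and the earlier one must have degree one more than the later one. Two chords are *interlaced* if their ends alternate.

For adjacent letters $A,B$, let $s$ exchange them, carrying their chords along. Define
$$T\rho=\begin{cases}0&\text{if $\rho$ joins $A$ to $B$},\\ s\rho+z\rho&\text{if $A,B$ are equal and their chords are not interlaced},\\ s\rho&\text{otherwise.}\end{cases}\tag{2}$$
This is the transfer rule for normal rulings [CP].

A *$\Gamma$-word* $X$ assigns a sequence of letters $X_h$ to each half-edge, such that $X_b$ is $X_a$ with degrees raised by $m_e$. Concatenation at each vertex makes it a word. It is *sorted* if degrees weakly increase along every $X_h$. A *diagram* is a $\Gamma$-word with a ruling.

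Let $R(\Gamma)$ be the $\mathbb Z[u^{\pm1}]$-module generated by diagrams, subject to the following relations. In each of them $A,B$ are adjacent letters of $X$, in this order, on one edge or leg, and $X'$ is the $\Gamma$-word obtained by exchanging them.

- **(R1)** On an edge $(a,b)$, we have $(X',T_a\rho)=(X,T_b\rho)$. Here $\rho$ is any ruling of the word obtained from $X$ by replacing $X_b$ with $X'_b$, and $T_a,T_b$ act on the two copies of the pair.
- **(R2)** On a leg, if $m=\deg A-\deg B\le0$, then $(X',T\rho)=u^{(-1)^m}(X,\rho)$.
- **(R3)** If $\rho$ joins $A$ to $B$ (at both half-edges, in the case of an edge), these letters and chords may be deleted.

To multiply $(X,\rho)$ by $(Y,\rho')$, write $X_1\cdots X_nY_1\cdots Y_n$ at each vertex, with the ruling $\rho\sqcup\rho'$. Move the letters of $Y$ leftwards one at a time, starting with the first, until the word is $X_1Y_1\cdots X_nY_n$. Apply $T$ at each step.

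Write $R(\Gamma;c)$ for the specialization $u=c\in\mathbb C^\times$.

### 1.4. Results

**Theorem A.** *The module $R(\Gamma)$ is an associative unital algebra and is free over $\mathbb Z[u^{\pm1}]$. It is the direct sum, over sorted $X$, of the spans $R_X$ of the diagrams on $X$. The rank of $R_X$ is the number of rulings of $X$ up to permutations of equal letters within each leg and each edge, acting simultaneously at the two half-edges.*

Let $\Gamma^\circ$ be $\Gamma$ with its legs removed. Let $\widetilde\Gamma$ be the double cover of $\Gamma^\circ$ in which an edge changes sheets exactly when $m_e$ is even. Its surface $\widetilde S$ is the orientation cover of the line field.

For an irreducible cuspidal complex representation $\sigma$ of $GL_r(k)$, put $v_\sigma=\sigma(-1)v^r$, where $\sigma(-1)=\pm1$ is the value of the central character. Write $\mathbf 1$ for the trivial character of $GL_1(k)$.

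**Theorem B (Jordan decomposition).** *For every $\Gamma$ and every $q$, there is an algebra isomorphism*
$$\mathcal H(\Gamma)\cong R(\Gamma;v)\ \otimes\bigotimes_{\sigma\cong\bar\sigma,\ \sigma\neq\mathbf 1}R(\Gamma^\circ;v_\sigma)\ \otimes\bigotimes_{\{\sigma,\bar\sigma\},\ \sigma\not\cong\bar\sigma}R(\widetilde\Gamma;v_\sigma).$$
*The tensor products are restricted, and $\sigma$ runs over the irreducible cuspidal representations of all $GL_r(k)$, $r\ge1$.*

In particular, $\mathcal H(\Gamma)$ has a basis whose structure constants are products of integer Laurent polynomials, independent of $q$, evaluated at the $v_\sigma$.

**Theorem C (Haiden's conjecture).** *For every graded marked surface and every finite field, Haiden's homomorphism $\Phi$ is injective. Under $\mathcal F^\vee(S,N)\simeq\mathcal C(\Gamma)$, its complexified image is the first factor $R(\Gamma;v)$.*

Thus $R(\Gamma;\sqrt q)$ is the Legendrian skein algebra at $q$, twisted by the Euler form. The other factors in Theorem B are therefore twisted skein algebras at $q^r$ of the unmarked surfaces $S$ and $\widetilde S$. The sign of $v_\sigma$ affects only the twist. Indeed, multiplying each ruling by $-1$ to the number of interlaced pairs turns $T$ at $u$ into $-T$ at $-u$.

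Our presentation is of skein type. We do not address the Serre-type presentation of the composition subalgebra conjectured in [CS1], nor non-perfect complexes over gentle algebras of infinite global dimension.

Several ideas come from earlier work. The relation between flagged complexes and tangles is Haiden's [H2]. He proposed an approach to his conjecture by gluing, in work with Cooper, and he motivates the local theory by the philosophy of cusp forms [H1, H3]. Our unitary normalization is in the spirit of the half-densities of Gorsky and Haiden [GH]. Theorem B is an analogue for surfaces of the decomposition of the Hall algebra of an elliptic curve [F, KSV].

## 2. Cuspidal functions on differentials

We use three facts about $GL_r(k)$.

1. An irreducible cuspidal representation has dimension $\prod_{i=1}^{r-1}(q^i-1)$ [G].
2. Self-dual irreducible representations are orthogonal [P].
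3. Every irreducible representation occurs in a representation parabolically induced from a sequence of cuspidals. The homomorphisms between two such induced representations are spanned by composites of the standard intertwiners exchanging adjacent terms ([HL], [C, Chapters 9–10]).

By the second fact, we can choose one unitary matrix representation in each cuspidal class so that the chosen set is closed under entrywise conjugation.

A *coloured letter* is a pair $A=(\sigma_A,\deg A)$, with $\sigma_A$ a chosen cuspidal of some $GL_r(k)$. We also write $A$ for the space $k^r$ placed in degree $\deg A$. In a ruling of a coloured word, chords must join conjugate colours. We define $T$ by (2), where equal letters have the same degree and the same colour $\sigma$, and $z$ is replaced by $z_\sigma=v_\sigma-v_\sigma^{-1}$.

For a coloured word $X$, let $\mathfrak n_X$ be the graded space of maps sending each letter into the sum of the earlier letters at its vertex. Put
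$$G_X=\prod_A GL(A),\qquad U_X=1+\mathfrak n_X^0,\qquad P_X=G_XU_X,\qquad \sigma_X=\boxtimes_A\sigma_A.$$
The group $P_X$ acts by conjugation, written $p\cdot d$, on the set $D(X)$ of acyclic differentials in $\mathfrak n_X^1$. Define
$$F(X)=\{f:D(X)\to\sigma_X\mid f(p\cdot d)=\sigma_X(p)f(d)\},$$
where $U_X$ acts trivially on $\sigma_X$. Functions are extended by zero outside $D(X)$. We give $F(X)$ the inner product
$$(f,f')=\frac1{|G_X|\{\mathfrak n_X\}}\sum_d(f(d),f'(d)).$$

For a ruling $\rho$, let $d_\rho$ be the differential which is the identity matrix along each chord. Let $t_\rho\in\sigma_X$ be the tensor product, over the chords, of the standard tensors $t=\sum_i\mathbf e_i\otimes\mathbf e_i$.

**Lemma 1.** *The space $F(X)$ has an orthogonal basis $(f_\rho)$ indexed by rulings, where $f_\rho$ is supported on $P_X\cdot d_\rho$ and $f_\rho(d_\rho)=t_\rho$.*

*Proof.* It suffices to treat one vertex, with letters $A_1,\dots,A_n$. By the normal form for filtered complexes [B], every orbit contains a differential $d$ of the following form: $A_i=\bigoplus_{j\ne i}A_{ij}$, and $d$ is a sum of isomorphisms $A_{ji}\to A_{ij}$ for $i<j$. The dimensions of the $A_{ij}$ classify the orbits.

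Fix $i$, and order the other indices as $i+1,\dots,n,1,\dots,i-1$. Suppose $j$ precedes $l$. Then every map $x:A_{il}\to A_{ij}$ extends to a chain map between the corresponding two-term summands, with its other component in $\mathfrak n_X^0$. If $l<i<j$, no other component is needed. In the remaining cases $j<l$, and the required component is a map $A_{li}\to A_{ji}$.

So the image in $G_X$ of the stabilizer of $d$ contains the unipotent radical of the parabolic subgroup of $GL(A_i)$ defined by this ordered decomposition. By cuspidality, $f(d)=0$ unless each $A_i$ has only one nonzero summand.

In that case we may take $d$ to be the identity along the pairs of a matching. The image of its stabilizer consists of the elements with equal components at matched letters. By Schur's lemma, this group has nonzero invariants in $\sigma_X$ exactly when matched colours are conjugate, and they are then spanned by $t_\rho$. ∎

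Put $\varphi_\rho=f_\rho/\|f_\rho\|$. If $X'$ is obtained from $X$ by exchanging adjacent letters $A,B$, define $\mathsf T:F(X)\to F(X')$ by
$$(\mathsf Tf)(d)=c_{AB}\sum_{x\in\operatorname{Hom}^0(A,B)}f((1+x)\cdot d),\qquad d\in D(X').\tag{3}$$
The constant is
$$c_{AB}=\begin{cases}|\operatorname{Hom}(A,B)|^{-1/2}&\text{if }\deg A=\deg B,\\ \big(\{\operatorname{Hom}(A,B)\}/\{\operatorname{Hom}(B,A)\}\big)^{1/2}&\text{otherwise.}\end{cases}$$
Letters carry their spaces and tensor factors with them. If $A,B$ are equal letters, exchanging these spaces and factors identifies $F(X')$ with $F(X)$.

**Lemma 2.** *In the bases $(\varphi_\rho)$, the operator $\mathsf T$ is $T$.*

*Proof.* Suppose first that the degrees differ. Then $P_X=P_{X'}$, and $\mathsf T$ is restriction to $D(X)\cap D(X')$, scaled to be isometric on functions supported there. The orbit of $d_\rho$ lies in this intersection unless $\rho$ joins $A$ to $B$. This proves the claim.

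Now suppose the degrees agree, so $D(X)=D(X')$. Let $U_0$ be the unipotent group of the word in which $A,B$ are merged. The group $GL(A\oplus B)$ acts on $U_0$-invariant functions by $(gf)(d)=f(g^{-1}\cdot d)$. Let $\Pi$ be averaging over $U=1+\operatorname{Hom}(B,A)$. The reverse operator $\mathsf T'$ is adjoint to $\mathsf T$, and
$$\mathsf T'\mathsf Tf=\sum_{x:A\to B}\Pi p_xf,\qquad p_x=\begin{pmatrix}1&0\\x&1\end{pmatrix}.$$
For $y:B\to A$, we have
$$\begin{pmatrix}1&y\\0&1\end{pmatrix}p_x\begin{pmatrix}1&-y\\0&1\end{pmatrix}=\begin{cases}p_x\operatorname{diag}(1+yx,1)&\text{if }xy=0,\\ p_x\operatorname{diag}(1,1-xy)&\text{if }yx=0.\end{cases}$$
If $x\ne0$ is not injective, the elements $1+yx$ in the first case form the unipotent radical of the stabilizer of $\ker x$. If $x\ne0$ is not surjective, the elements $1-xy$ in the second case form that of $\operatorname{im}x$. Averaging over them gives $\Pi p_xf=0$, by cuspidality.

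If $x$ is bijective, then $p_x\in Uw\operatorname{diag}(x,-x^{-1})U$, where $w$ exchanges $A$ and $B$. Schur orthogonality gives
$$\sum_{x\in GL_r(k)}\sigma_A(x^{-1})\otimes\sigma_B(-x)=\delta_{\sigma_A,\sigma_B}\,\sigma_A(-1)\frac{|GL_r(k)|}{\dim\sigma_A}\operatorname{flip}.$$
The fraction equals $q^{r(r-1)/2}(q^r-1)$. For equal letters, $\mathsf T=q^{r^2/2}\,\Pi w\operatorname{flip}$. Therefore
$$\mathsf T'\mathsf T=1\ \text{ for different colours},\qquad \mathsf T^2=1+z_\sigma\mathsf T\ \text{ for equal colours }\sigma.\tag{4}$$

Suppose the chords at $A,B$ are interlaced. Apply the stabilizer argument of Lemma 1 to the merged letter. It shows that every coset $pU_0$ with $p\in U$ meets the stabilizer of $d_\rho$. Thus $P_X\cdot d_\rho=G_XU_0\cdot d_\rho$, and $\mathsf Tf_\rho$ is supported on $P_{X'}\cdot d_\rho$.

If $p_x\cdot d_\rho=p\cdot d_\rho$ with $p\in G_XU_0$, then $p^{-1}p_x\in P_{X'}$ stabilizes $d_\rho$, so $\sigma_X(p)$ fixes $t_\rho$. Hence each term of the sum (3) at $d_\rho$ is $0$ or $t_\rho$, and the term $x=0$ is $t_\rho$. So $\mathsf T\varphi_\rho$ is a positive multiple of $\varphi_{s\rho}$. By (4) and orthogonality its norm is one. Thus $\mathsf T\varphi_\rho=\varphi_{s\rho}$.

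If the chords are not interlaced, those of $s\rho$ are. Then $\varphi_\rho=\mathsf T'\varphi_{s\rho}$, and (4) gives the remaining cases of (2). ∎

From now on we write $T$ for both operators.

**Gaussian elimination.** Let $A,B$ be adjacent letters of conjugate colours, with $\deg A=\deg B+1$. Delete them to obtain $X^0$. Let $Y_-$ and $Y_+$ be the sums of the earlier and the later letters at their vertex.

Consider a differential $d\in\mathfrak n_X^1$, not necessarily acyclic, whose component $g:B\to A$ is invertible. Let $\alpha:B\to Y_-$ and $\beta:Y_+\to A$ be its components, and put $p=1+\alpha g^{-1}-g^{-1}\beta$. Conjugation by $p^{-1}$ removes $\alpha$ and $\beta$, and $d^2=0$ then forces the result to split. Hence
$$d=p\cdot(d^0\oplus g).\tag{5}$$
This gives a bijection $d\leftrightarrow(d^0,g,\alpha,\beta)$, in which $\alpha,\beta$ are arbitrary maps of degree one.

The complexes $\operatorname{Hom}(A\oplus B,Y_-)$ and $\operatorname{Hom}(Y_+,A\oplus B)$, with differentials induced by $g$, are acyclic. Their $1$-cocycles are the possible $\alpha$ and $\beta$. Therefore
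$$\#(\alpha,\beta)=\{\mathfrak n_X\}/\{\mathfrak n_{X^0}\}.\tag{6}$$
If $\rho$ joins $A$ to $B$ and $\rho^0$ is the remaining ruling, we obtain
$$f_\rho(d)=f_{\rho^0}(d^0)\otimes(\sigma_A(g)\otimes1)t,\qquad \|f_\rho\|^2=\kappa\|f_{\rho^0}\|^2,\qquad \kappa=\frac{\dim\sigma_A}{|GL(A)|}.\tag{7}$$

## 3. Proof of Theorem B

In a *coloured $\Gamma$-word*, corresponding letters of $X_a$ and $X_b$ have conjugate colours, and all letters on legs have colour $\mathbf 1$. Let $R^{\rm col}$ be the complex vector space generated by coloured diagrams, modulo (R1)–(R3), with $u=v$ in (R2). Coloured diagrams are multiplied by the rule of §1.3.

For such a word $X$, let $V_h$ be the sum of the letters of $X_h$. A superscript $\Gamma$ on $\mathfrak n_X$, $G_X$ or $D(X)$ means that the diagonal blocks at $a$ and $b$ must agree for every edge. Let $\operatorname{tr}:\sigma_X\to\mathbb C$ contract corresponding letters at $a$ and $b$ by the standard bilinear form. If $\ell$ is the number of letters on legs, put
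$$\nu_X=\frac{(q-1)^{\ell/4}\,v^{-\sum_{(a,b)}\binom{\chi(V_a)}2}}{|G_X^\Gamma|\,\{\mathfrak n_X^\Gamma\}},\qquad \langle f\rangle=\nu_X\sum_{d\in D^\Gamma(X)}\operatorname{tr}f(d)\,[V,d]\in\mathcal H(\Gamma).$$

**Proposition 3.** *The assignment $(X,\rho)\mapsto\langle\varphi_\rho\rangle$ respects (R1)–(R3).*

*Proof.* **(R1).** If the degrees differ, both sides are sums over the $d$ with $d_a=d_b$ and with no component between $A$ and $B$. Their coefficients agree, because $\nu_{X'}=c_{AB}^{-2}\nu_X$ and $c_{BA}=c_{AB}^{-1}$.

If the degrees agree, then $\nu_X=\nu_{X'}$, and $c_{AB}=c_{BA}$. The function $f$ is invariant under $1+\operatorname{Hom}(B,A)$ at $a$ and under $1+\operatorname{Hom}(A,B)$ at $b$. For $p=1+x$ with $x:A\to B$, substitute $d\mapsto(p_ap_b)^{-1}\cdot d$ in the corresponding term of $\langle T_af\rangle$. This preserves $D^\Gamma(X)$ and isomorphism classes. It replaces $f(p_a\cdot d)$ by $f(p_b^{-1}\cdot d)=f(d)$. The same argument applies to $\langle T_bf\rangle$. So both sides equal
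$$\nu_X\,|\operatorname{Hom}(A,B)|^{1/2}\sum_{d\in D^\Gamma(X)}\operatorname{tr}f(d)\,[V,d].$$

**(R2).** For equal degrees, the $q$ terms in (3) contribute equally, so the factor is $q^{-1/2}q=v$. For $m<0$ we have $D(X)\subset D(X')$, and the factor is $c_{AB}\nu_{X'}/\nu_X=c_{AB}^{-1}=v^{(-1)^m}$.

**(R3).** On a leg, (5) gives $[V,d]=[V^0,d^0]$. By (6) and (7), both $\langle f_\rho\rangle$ and $\|f_\rho\|$ are $(q-1)^{-1/2}$ times their values for $\rho^0$.

On an edge, apply (5) first at $a$ and then at $b$. Elimination at one half-edge does not change the other diagonal blocks. Applying (5) to the diagonal blocks themselves shows that $d_a=d_b$ holds exactly when

- the two maps $g$ agree,
- $d_a^0=d_b^0$, and
- the parts of $(\alpha,\beta)$ inside the two diagonal blocks agree.

Under these conditions, the product of the two conjugating elements is an isomorphism in $\mathcal C(\Gamma)$ that splits off a contractible object. So again $[V,d]=[V^0,d^0]$.

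We have $\{\mathfrak n_X^\Gamma\}=\{\mathfrak n_X\}/\prod_{(a,b)}\{\mathfrak n_{X_a}\}$. Thus, by (6), the number of allowed choices of the maps $\alpha,\beta$ is $\{\mathfrak n_X^\Gamma\}/\{\mathfrak n_{X^0}^\Gamma\}$. By unitarity, the two tensors in (7) contract to $\dim\sigma_A$. Summing over $g$ gives $\langle f_\rho\rangle=\kappa\langle f_{\rho^0}\rangle$. Two chords were removed, so also $\|f_\rho\|=\kappa\|f_{\rho^0}\|$. ∎

**Proposition 4.** *This assignment takes the product of diagrams to the product (1).*

*Proof.* Let $(X,\rho)$ and $(Y,\rho')$ have underlying spaces $V$ and $V'$, and let $Z$ be the shuffled $\Gamma$-word.

At each vertex, every extension of two acyclic complexes splits. The number of extension differentials is $\{\operatorname{Hom}_k(\bigoplus V'_h,\bigoplus V_h)\}$. It follows that the unit vector $\varphi=\varphi_{\rho\sqcup\rho'}$ is supported on differentials preserving $V$, and that on these
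$$\varphi(d)=\varphi_\rho(d|_V)\otimes\varphi_{\rho'}(d\bmod V).$$

Put $W=\bigoplus_{i<j}\operatorname{Hom}_k(V_j,V'_i)$. It is the sum of the spaces $\operatorname{Hom}(A,B)$ over the pairs exchanged in the shuffle. The composite $T_{\rm sh}$ of the exchanges satisfies
$$(T_{\rm sh}\varphi)(d)=c\sum_{x\in W^0}\varphi((1+x)\cdot d),\qquad d\in D(Z),\quad c=\prod c_{AB}.$$
This follows from (3) by induction on the number of exchanges. For equal degrees the domain does not change. For different degrees, a newly allowed $d$ has a nonzero component $A\to B$. So do all its conjugates under the current unipotent group, and $\varphi$ vanishes on them.

The group $1+W^0$ preserves $D^\Gamma(Z)$ and isomorphism classes. The elements of $D^\Gamma(Z)$ that preserve $V$ and are acyclic on it are exactly the extensions in (1). Moreover,
$$\mathfrak n_Z^\Gamma=\mathfrak n_X^\Gamma\oplus\mathfrak n_Y^\Gamma\oplus\operatorname{Hom}(V',V)\oplus W.$$
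Hence $\langle T_{\rm sh}\varphi\rangle$ is the untwisted Hall product of $\langle\varphi_\rho\rangle$ and $\langle\varphi_{\rho'}\rangle$, multiplied by
$$\frac{c\,|W^0|}{\{W\}}\;v^{-\sum_{(a,b)}\chi(V_a)\chi(V'_a)}.$$
Checking one pair $A,B$ at a time gives $c|W^0|/\{W\}=v^{-\chi(W)}$. Finally, expanding $\big(\sum\chi(V_h)\big)\big(\sum\chi(V'_h)\big)=0$ at each vertex gives
$$\chi(W)+\sum_{(a,b)}\chi(V_a)\chi(V'_a)+\chi(\operatorname{Hom}(V',V))=0.$$
So the factor is the twist in (1). ∎

Call $(V,d)$ *minimal* if all $d_h=0$. By Gaussian elimination, every object is isomorphic to a minimal one. A homotopy equivalence between minimal objects has invertible diagonal blocks, so it is a strict isomorphism. Therefore $\mathcal H(\Gamma)=\bigoplus_V\mathcal H_V$, where $\mathcal H_V$ is spanned by the minimal objects with the graded dimensions of $V$.

Let $Q_V$ be the sum of the spaces $F(X)$ over sorted coloured $\Gamma$-words with these dimensions, modulo the instances of (R1) and (R2) with $\deg A=\deg B$.

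**Proposition 5.** *The maps $Q_V\to\mathcal H_V$ and $R^{\rm col}\to\mathcal H(\Gamma)$ are bijective.*

*Proof.* **Sorted diagrams span.** Suppose $A,B$ are adjacent on an edge or leg, with $\deg A>\deg B$.

- If they are joined wherever they occur, delete them by (R3).
- If they are joined at exactly one end of an edge, the diagram is zero by (R1).
- If they are not joined, exchange them by (R1) or (R2).

This process terminates. It remains to prove that $Q_V\to\mathcal H_V$ is bijective.

Let $E$ be the space of functions on the acyclic differentials in $\bigoplus_{i<j}\operatorname{Hom}^1(V_j,V_i)$ that are invariant under $1+\bigoplus_{i<j}\operatorname{Hom}^0(V_j,V_i)$. It is a representation of $\prod_hGL(V_h)$, where $GL(V_h)$ denotes graded automorphisms. By the description of isomorphisms above, $\mathcal H_V$ is the space of coinvariants of $E$ under the subgroup defined by $g_a=g_b$.

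For sorted words, $\mathfrak n_{X_h}^1=0$. Hence
$$F(X)=(E\otimes\sigma_X)^{\prod_hP_{X_h}}.$$
The quotient $Q_V$ and its map to the coinvariants are thus additive and natural in $E$. We may replace $E$ by an irreducible summand $\boxtimes_h\pi_h$. Both sides then become tensor products over edges and legs, and we compare the factors.

**An edge.** Write $G=GL(V_a)$, $\pi_a=\pi$ and $\pi_b=\overline{\pi'}$. For a sorted sequence $Y$ with underlying space $V_a$, put
$$J_\pi(Y)=(\pi\otimes\sigma_Y)^{P_Y}=\operatorname{Hom}_G(\operatorname{Ind}_{P_Y}^G\bar\sigma_Y,\pi).$$
The factor of $Q_V$ is
$$\Big(\bigoplus_YJ_\pi(Y)\otimes\overline{J_{\pi'}(Y)}\Big)\Big/\big(Tf\otimes\overline{f'}-f\otimes\overline{Tf'}\big).$$
The two operators $T$ here are adjoint. So the dual of this quotient consists of the families of maps $J_\pi(Y)\to J_{\pi'}(Y)$ that commute with all $T$.

The operators $T$ are the standard intertwiners. By the third fact in §2, they generate all morphisms among the induced representations, and these contain every irreducible. By Yoneda's lemma, the dual is therefore $\operatorname{Hom}_G(\pi,\pi')$.

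Thus both this factor and $(\pi\otimes\overline{\pi'})_G$ have dimension one if $\pi\cong\pi'$, and are zero otherwise. In the first case the map is nonzero, since it sends $f\otimes\bar f$ to a positive multiple of $\|f\|^2$.

**A leg.** The factor is the space of Borel invariants of $\pi_h$, modulo $T-v$. These invariants are either zero or a simple Hecke module that determines $\pi_h$. The module with $T=v$ belongs to the trivial representation. So the factor maps isomorphically onto the coinvariants of $\pi_h$. ∎

**Separating the colours.** Define the *type* of a letter $(\sigma,m)$ to be $\sigma$ if $m$ is even and $\bar\sigma$ if $m$ is odd. Equal letters have the same type, and so do the two ends of a chord. Passing along an edge preserves the type if $m_e$ is odd and conjugates it if $m_e$ is even.

A coloured diagram therefore determines a family of uncoloured diagrams, almost all empty.

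- The letters of type $\mathbf 1$ form a diagram on $\Gamma$.
- The letters of any other self-conjugate type form a diagram on $\Gamma^\circ$.
- For $\sigma\ne\bar\sigma$, the letters of types $\sigma$ and $\bar\sigma$, placed on the two sheets, form a diagram on $\widetilde\Gamma$.

Every such family occurs. Two coloured diagrams give the same family exactly when they differ by the interleaving of different types along the edges.

On letters of different types, $T$ is the plain exchange. So (R1) for such letters says exactly that the interleaving does not matter. Every other relation involves adjacent letters of one type, and is a defining relation of the corresponding factor at $u=v_\sigma$. Each defining relation of a factor arises in this way, by choosing an interleaving in which its two letters are adjacent.

Hence $R^{\rm col}$ is the tensor product in Theorem B as a vector space. In a product of diagrams, different types pass each other by plain exchanges, and each type undergoes its own shuffle. So the product is computed factor by factor. With Propositions 3–5, this proves Theorem B. ∎

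## 4. Proof of Theorem A

For sorted uncoloured $X$, let $R'_X$ be the free $\mathbb Z[u^{\pm1}]$-module on its rulings, modulo the equal-degree instances of (R1) and (R2). We show that $R'_X$ is free.

Let $H_n$ be the Hecke algebra of the symmetric group $\mathfrak S_n$, with $T_i^2=1+zT_i$. Its anti-involution fixing the $T_i$ lets us interchange left and right modules.

A *network* is a finite collection of nodes. A node of width $n$ is one of the following:

- the regular bimodule $H_n$, with two *ports*, its left and right actions;
- the rank one module $T_i\mapsto u$, with one port.

Each port is divided into intervals by a composition of $n$. All the intervals are matched in pairs of equal length. The *value* of the network is the tensor product of its nodes, modulo equality of the actions of corresponding generators in matched intervals.

**Lemma 6.** *The value of a network is free.*

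*Proof.* Induct on the largest width $n$, and then on the number of nodes of that width.

A rank one node of width $n$ with a properly divided port can be replaced by narrower rank one nodes.

An undivided port of width $n$ is matched with another such port. If they belong to different nodes, merge the nodes using $H_n\otimes_{H_n}M=M$; two rank one nodes give the ground ring. If they belong to the same node, it splits off as a tensor factor $H_n/[H_n,H_n]$, which is free [GP, §8.2].

The remaining case is a regular node of width $n$ whose ports are both properly divided, by compositions $\lambda$ and $\mu$. The Mackey decomposition [GP, §9.1] gives an isomorphism of bimodules
$$H_n\cong\bigoplus_\gamma H_\lambda\otimes_{H_\gamma}H_\mu.$$
Here $\gamma$ runs over the nonnegative integer matrices with row sums $\lambda$ and column sums $\mu$. Each summand replaces the node by narrower regular nodes. ∎

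Call the letters of one degree in one $X_h$ a *block*. The operators $T$ define an action of the tensor product $H$ of the Hecke algebras of the blocks. Indeed, by Lemma 2 the Hecke relations hold at $u=\sqrt q$ for every $q$, so they hold identically. The action preserves the *shape* of a ruling, meaning the number of chords between each pair of blocks.

Each shape has a unique ruling $\rho_0$ in which chords meeting a common block are always interlaced. To obtain it, order the ends in each block by the cyclic order of their partner blocks, and join each pair of blocks in an order-preserving way.

The ruling $\rho_0$ generates the span of its shape. Any other ruling $\rho$ has adjacent letters in a block with non-interlaced chords. Then $\rho=T(s\rho)$, and $s\rho$ has more interlaced pairs.

If $\rho_0$ joins adjacent positions $i,i+1$ of one block to adjacent positions $j,j+1$ of another, then $T_i\rho_0=T_j\rho_0$. The quotient of $H$ by the left ideal generated by these elements $T_i-T_j$ is an induced module. It is free of rank
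$$\prod_{\text{blocks}}(\text{size})!\Big/\prod_{\text{pairs of blocks}}(\text{number of chords})!.$$
This is also the number of rulings of the given shape, so the quotient is isomorphic to their span.

After imposing (R1) and (R2), this span becomes the value of a network. There is a regular node for each block. The right ports are divided and matched according to $\rho_0$. The left ports are matched along edges, or with rank one nodes on legs. By Lemma 6, $R'_X$ is free.

The reduction to sorted diagrams in Proposition 5 works over $\mathbb Z[u^{\pm1}]$. So $\bigoplus_XR'_X\to R(\Gamma)$ is onto. By Proposition 5, an element of its kernel vanishes at every $u=\sqrt q$, and so it is zero by freeness. Hence $R(\Gamma)=\bigoplus_XR_X$, with $R_X=R'_X$. At $u=1$ the equal-degree operators $T$ are plain exchanges, which gives the stated rank.

By Propositions 4 and 5, the product is well defined and associative at every $u=\sqrt q$. By freeness, it is so over $\mathbb Z[u^{\pm1}]$. The empty diagram is the unit. ∎

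## 5. Proof of Theorem C

Write $\mathrm{Sk}$ for Haiden's skein algebra, specialized at $q$ and complexified. For sorted $X$, write $R_X(v)\subset\mathcal H(\Gamma)$ for the specialization of $R_X$.

We construct subspaces $\mathrm{Sk}_X$ that span $\mathrm{Sk}$ and have dimension at most $\dim R_X(v)$. We then show that their images contain the independent subspaces $R_X(v)$.

### 5.1. Haiden's constructions

The space $\mathrm{Sk}$ is spanned by graded Legendrian links in $(S\times\mathbb R,\,d\zeta+\theta)$ with ends on $N\times\mathbb R$, where $\theta$ is a Liouville form. The relations are the local relations (S1)–(S3) and the boundary relations (S1b), (S2b) of [H1, §1.1]. We use the following facts.

**Boundary relations.** In a front, (S2b) erases a cusp whose two strands end at $N$, at the cost of a scalar. Relation (S1b) does the same for a crossing next to $N$, provided that $\deg(\text{lower})\le\deg(\text{upper})$ on its inner side. For equal degrees the scalar is $q$.

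**Tangles.** The main theorem of [H2] identifies tangles in $J^1[0,1]$, modulo (S1)–(S3), with a convolution category of completely flagged complexes. Its morphism spaces have bases given by the equivalence classes of triples consisting of two flag-lowering differentials and a quasi-isomorphism between them. Reading ends from bottom to top, we need two consequences.

- **(a)** The module of tangles with no left ends and with right ends $X$ is isomorphic to $F(X)$, with all colours trivial. A crossing of equal-degree strands acts by the usual Hecke generator $vT$.
- **(b)** If $\deg A>\deg B$, the identity of $(A,B)$ is a linear combination of the double crossing and, when $\deg A=\deg B+1$, a pair of cusps. These factor through $(B,A)$ and the empty word, respectively. Indeed, these tangles are nonzero multiples of the one or two basis elements of the endomorphism space.

**The map $\Phi$.** By [H1, §1.2],
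$$\Phi(L)=c_L\sum_{\mathcal E}\sum_\delta[L,\mathcal E,\delta],\qquad c_L>0,$$
where $\mathcal E$ runs over rank one local systems and $\delta$ over Maurer–Cartan elements.

At a double point of the projection of $L$ to $S$, consider the morphism from the upper branch to the lower one. There is a coordinate of $\delta$ when this morphism has degree one, and an equation when it has degree two.

Structure maps count immersed polygons with convex corners. The element $\delta$ is inserted at degree-one corners where the boundary, traversed with the polygon on its left, drops from the upper branch to the lower one. We call these *$\delta$-corners*. A Maurer–Cartan equation counts polygons with one additional, distinguished corner. Signs will play no role.

### 5.2. The upper bound

Two Liouville forms inducing the same orientation are joined by a segment of Liouville forms. By Moser's argument, their completions are exact symplectomorphic by a map that is conical at infinity [CE, Chapter 11]. An isotopy of $N$ is induced by a conical Hamiltonian flow. These maps, and the Liouville flow, lift to contactomorphisms carrying link diagrams to link diagrams. They preserve the skein relations and the polygon counts. We may therefore choose $\theta$, and enlarge $S$ inside its completion when convenient.

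Choose a Weinstein structure with a $0$-handle for each vertex of $\Gamma$ and a $1$-handle for each edge. Each $0$-handle sweeps out an embedded plane with $\theta=(x\,dy-y\,dx)/2$. Arrange that its half-edges $h=1,\dots,n$ follow the rays $y=hx$, $x>0$.

With the height $Z=\zeta+xy/2$, the contact form is $dZ-y\,dx$. The lift $\zeta=0$ of the graph has fronts $Z=hx^2/2$. Homotope the line field to be vertical in the half-planes $x\le1$.

The remainder of each edge or leg lies in a thin band, which we identify with a neighbourhood of the zero section in the cotangent bundle of an interval. Near $x=1$, the resulting jet coordinates are $(x,\,y-hx,\,Z-hx^2/2)$, up to reversing the interval.

The backward Liouville flow pushes any link close to the lifted graph. Cutting at $x=1$ then gives a tangle in each half-plane and a tangle in each band. The ends belonging to $h$ have height near $h/2$, so the half-edges appear in their given order.

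Conversely, matching tangles can be glued, after rescaling the band tangles in height. Isotopies and skein relations in the pieces remain valid after gluing. Crossings and cusps can be slid from a band into an adjoining half-plane.

Let $\mathrm{Sk}_X$ be the span of the links whose fronts in the bands are parallel strands, labelled by the $\Gamma$-word $X$. By the preceding discussion, these spaces span $\mathrm{Sk}$.

If $X$ is not sorted, insert relation (b) in a band. On an edge, slide its two halves to the two ends. On a leg, slide the inner half inward and erase the outer half by a boundary relation. This either shortens the word or removes an inversion. Hence
$$\mathrm{Sk}=\sum_{X\text{ sorted}}\mathrm{Sk}_X.\tag{8}$$

By (a), $\mathrm{Sk}_X$ is a quotient of $F(X)$. Sliding an equal-degree crossing through an edge gives (R1), and erasing it at a leg gives (R2). Thus, for sorted $X$,
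$$\dim\mathrm{Sk}_X\le\dim R_X(v).\tag{9}$$

### 5.3. Evaluation on arcs

Large rectangles in the half-planes, together with the bands, form a regular neighbourhood of the graph. Extend the segment where the band at $h$ meets its rectangle across the complementary collar. This gives disjoint arcs $\gamma_h$ with ends on $\partial S\setminus N$. They cut $S$ into a polygon for each vertex, a quadrilateral for each edge, and a half-disk for each leg.

For an object $L$ of $\mathcal F^\vee$, let $V_h=\operatorname{Hom}(\gamma_h,L)$ be the Floer complex, graded by Maslov potential. Multiplication by the successive boundary paths $\gamma_i\to\cdots\to\gamma_j$ gives maps $d_{ij}:V_j\to V_i$. They define a filtered differential $d$. It is acyclic, because the sides of a polygon form a zero twisted complex [HKK, §3]. The boundary path across the quadrilateral of an edge gives a quasi-isomorphism $g_e:V_a\to V_b$.

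Passing to the cohomology of the $V_h$, and identifying along the $g_e$, gives a minimal object $\Psi(L)$ of $\mathcal C(\Gamma)$. This is the standard comparison functor of §1.2.

For injectivity we need only that $\Psi$ is defined on isomorphism classes. This holds because an isomorphism of objects induces a filtered chain map that is a quasi-isomorphism on each $V_h$ and commutes with the $g_e$ up to homotopy.

### 5.4. Test links

Fix a sorted diagram $(X,\rho)$. We construct a link $L_\rho\in\mathrm{Sk}_X$.

**At a vertex,** stack one left cusp for each chord, and number the cusps from bottom to top. Follow them by the positive permutation braid taking the two strands of each cusp to the two ends of its chord.

Put this front in Ng's resolved position [N]. Its projection to $S$ is then the front with rounded cusps, with the descending strand on top at each crossing. At the right end, slopes increase with height. Consequently, each arc is embedded, and at every crossing the arc with the higher number is on top.

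After shrinking this tangle, we can extend it to any prescribed ends whose slopes increase with height. We keep the slopes ordered, so no further crossings appear.

**In an edge band,** choose generic disjoint fronts whose successive height gaps are strictly concave, increasing at the $a$-end and decreasing at the $b$-end. In the projection, every two strands cross exactly once. At such a crossing, the morphism from upper to lower has degree
$$1+\deg(\text{lower})-\deg(\text{upper})\le1.$$
So there are no equations here, and there is one coordinate $\xi_{ij}$ of $\delta$ for each pair $i<j$ of strands of equal degree.

**In a leg band,** let the projected strands meet only at $N$. A morphism there from an upper end to a lower end has degree $\deg(\text{lower})-\deg(\text{upper})\le0$. It contributes neither a coordinate nor an equation.

**Lemma 7.** *For $L_\rho$, all $d_h$ vanish. Every polygon contributing to the Maurer–Cartan equations, to $d$, or to a map $g_e$ lies in a single piece of the cut surface.*

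*Proof.* Consider a polygon with one side on $\gamma_h$, all other sides on $L_\rho$, and only $\delta$-corners between those other sides. It is a term of the Floer differential, so its output on $\gamma_h$ has degree one more than its input. By Stokes' theorem,
$$Z(\text{input})-Z(\text{output})=\text{area}+\sum(\text{height drops at the corners})>0.$$
This contradicts the sortedness of $X_h$. So no such polygon exists, and $d_h=0$.

Now suppose one of the polygons in the statement crosses some $\gamma_h$. Cut its domain along the inverse images of all the arcs. The pieces form a tree with at least two leaves. The distinguished corner, or the connected part of the boundary not on $L_\rho$, lies in just one piece. A leaf other than that piece is a polygon of the kind just excluded. ∎

**Proposition 8.** *We have $\Psi\Phi(\mathrm{Sk}_X)\supseteq R_X(v)$.*

*Proof.* Represent local systems by placing a scalar in $k^\times$ on each strand at one end of each quadrilateral. Every closed component passes through a quadrilateral, so all isomorphism classes of local systems occur, equally often.

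By Lemma 7, the Maurer–Cartan equations and the differential $d$ involve only the coordinates $\delta'$ in the vertex pieces. The $\xi_{ij}$ are free. The map $g_e$ depends only on the $\xi_{ij}$ and the scalars in its own quadrilateral.

**The gluing maps.** The map $g_e$ counts paths crossing the quadrilateral that turn only from higher strands to lower ones. Up to an invertible diagonal factor given by the local system, it is unitriangular. Its $(i,j)$ entry is $\pm\xi_{ij}$ plus a polynomial in the $\xi_{i'j'}$ with $[i',j']\subsetneq[i,j]$. Thus the coordinates and scalars parametrize bijectively the Borel subgroup $P_{X_a}$ of $GL(V_a)$. Therefore
$$\Psi\Phi(L_\rho)=c\sum_{\delta'}\ \sum_{g\in\prod_eP_{X_a}}[V,\,g\cdot d(\delta')],\qquad c>0,$$
where $g$ acts at the first half-edge of each edge.

For $p\in P_X$, the class $[V,p\cdot d]$ depends only on the elements $p_b^{-1}p_a$ formed from its diagonal blocks. So the inner sum is proportional to the sum over the whole orbit $P_X\cdot d(\delta')$. If this orbit has ruling $\rho(\delta')$, we obtain
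$$\Psi\Phi(L_\rho)=\sum_{\delta'}c_{\delta'}\,\langle\varphi_{\rho(\delta')}\rangle,\qquad c_{\delta'}>0.\tag{10}$$

**Triangularity.** The arcs in each vertex piece are embedded, so there are no monogons, and $\delta'=0$ is a solution. Each arc cuts off exactly one polygon contributing to $d(0)$. Hence $d(0)$ equals $d_\rho$ up to signs, and $\rho(0)=\rho$.

For general $\delta'$, conjugate $d(\delta')$ by the diagonal matrix with entry $\tau^{-j}$ at both ends of arc number $j$. Every $\delta$-corner passes from a higher-numbered arc to a lower-numbered one. So every nonconstant monomial is multiplied by a positive power of $\tau$, and the limit at $\tau=0$ is $d(0)$.

Thus, over $\bar k$, the orbit of $d_\rho$ lies in the closure of the orbit of $d_{\rho(\delta')}$. Either the two rulings agree, or the second orbit has larger dimension.

Order the rulings by orbit dimension. Then (10) is a triangular system with positive diagonal entries. So every $\langle\varphi_\rho\rangle$ is a linear combination of the images of the test links. ∎

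### 5.5. Conclusion

By (9) and Proposition 8, $\Psi\Phi$ maps $\mathrm{Sk}_X$ isomorphically onto $R_X(v)$. By Proposition 5, the spaces $R_X(v)$ are linearly independent. By (8), the spaces $\mathrm{Sk}_X$ span $\mathrm{Sk}$.

Hence $\Psi\Phi$ is injective, with image $\bigoplus_XR_X(v)=R(\Gamma;v)$. It follows that $\Phi$ is injective over $\mathbb C$, and therefore over $\mathbb Q$. This proves Theorem C. ∎
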